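\documentclass{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{defi}[prop]{Definition}
\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\NN}{\mathfrak N}\newcommand{\MM}{\mathfrak M}\newcommand{\Qq}{\mathfrak Q}
\newcommand{\rr}{\mathfrak r}\newcommand{\qq}{\mathfrak q}\newcommand{\pp}{\mathfrak p}
\newcommand{\el}{\mathfrak l}\newcommand{\cc}{\mathfrak c}\newcommand{\ee}{\mathbf e}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cS}{\mathcal S}\newcommand{\cX}{\mathcal X}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Gal}{\mathrm{Gal}}\newcommand{\Pic}{\mathrm{Pic}}
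\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\Fr}{\mathrm{Fr}}\newcommand{\N}{\mathrm N}
\DeclareMathOperator{\Tr}{Tr}\DeclareMathOperator{\nr}{nr}\DeclareMathOperator{\dv}{div}
\DeclareFontEncoding{OT2}{}{}
\newcommand{\Sha}{\mbox{\fontencoding{OT2}\fontfamily{wncyr}\fontseries{m}\fontshape{n}\selectfont Sh}}

\begin{document}
\title{Yoshida lifts and the finiteness of Shafarevich-Tate groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{11G40, 11F46, 11F80, 11G18}

\begin{abstract}
Let $f$ and $g$ be Hilbert newforms of parallel weight $2$ and trivial character, over a totally real field of odd degree, neither being an unramified twist of the other. (Over $\QQ$ this just says that $f\neq g$.) We prove that the $\lambda$-adic Bloch-Kato Selmer group of $f\otimes g$, at the near-central point $1$, is zero for all but finitely many $\lambda$. Hence the whole Shafarevich-Tate group is finite. There is no hypothesis on levels, Galois images, ordinarity or $p$-adic regulators.

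Pairing a Selmer class with CM points on a product of two Shimura curves, we get the Fourier coefficients of a kind of Yoshida lift modulo $\lambda$. A reciprocity law shows that the lift of a non-zero class is non-zero. A descent on discriminants shows that, for large $\lambda$, the lift must vanish, as its analogue in characteristic zero does.
\end{abstract}
\maketitle

\section{Introduction}
Bloch and Kato \cite{BK} attach to a motive a group $\Sha$, which generalises the class group of a number field and the Shafarevich-Tate group of an elliptic curve. Their formula for $L$-values presupposes that it is finite. Each primary part is finite by construction, so the problem is to show that almost all of them vanish. Kolyvagin \cite{Ko} did this for elliptic curves of analytic rank at most one, and Flach \cite{Fl2} for the symmetric square of an elliptic curve. For adjoint motives of modular forms it follows from the Taylor-Wiles method \cite{DFG}.

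Let $F$ be a totally real field of odd degree, and let $f$ and $g$ be cuspidal Hilbert newforms over $F$, of parallel weight $2$, trivial character and arbitrary levels. Suppose that $g$ is not the twist of $f$ by a character (possibly trivial) of the narrow class group. Let $V_\lambda\supset\MM_\lambda$ be the $\lambda$-adic realisation of $M_f\otimes M_g(1)$ and its natural lattice. (See \S 1.1 for definitions.) Our main result, Theorem \ref{main}, is that
$$H^1_f(F,V_\lambda/\MM_\lambda)=0\quad\text{for all but finitely many }\lambda .$$
Hence $\Sha$ is finite at both near-central points of $L(f\otimes g,s)$.

B\"ocherer, Dummigan and Schulze-Pillot \cite{BDS}, and Agarwal and Klosin \cite{AK}, constructed elements of near-central Selmer groups, for forms of unequal weights over $\QQ$, from congruences between Yoshida lifts and non-lifts. See \cite{HP} for families. Upper bounds over $\QQ$ have come from the Euler system of Beilinson-Flach elements \cite{LLZ,KLZ}, at ordinary primes with large Galois image. When the weights are equal there are no critical values, and that method needs the non-vanishing of a $p$-adic regulator, or of a $p$-adic $L$-value outside the range of interpolation. To deduce the finiteness of $\Sha$ from it, one would need a motivic class to be indivisible in Galois cohomology at almost every prime.

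We use Yoshida lifts in the direction opposite to \cite{BDS}, passing from a Selmer class to a Fourier series. The definite quaternion algebra is replaced by the algebra of a Shimura curve $X$. A Selmer class $s$ modulo $\lambda$ can be cupped with the Kummer classes of two Heegner points, giving a functional $t$ on zero-cycles on $X\times X$ (Sections 2 and 3). The values of $t$ on Kudla's special cycles $Z(T)$, indexed by binary quadratic forms, are the Fourier coefficients. Sections 4 and 5 give relations among the $Z(T)$, coming from Jacobi forms. In Section 6 we show that a complex solution of these relations would be a Siegel cusp form whose existence is forbidden by a root number. So each $t(Z(T))$ vanishes for almost all $\lambda$. In Section 7 the exceptional set is made independent of $T$. On the other hand, a local calculation in Section 8 shows that a certain combination of the $t(Z(T))$ is non-zero if $s$ is.

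Several of the ideas have been used before. The cup product is a Cassels-Tate pairing, as in \cite{Fl1,MS}, and generating an $H^2$ by cup products of special classes is the theme of \cite{McS}. The generating series is Kudla's \cite{Ku}. That its Fourier-Jacobi coefficients are governed by the theorem of Gross, Kohnen and Zagier \cite{GKZ} is due to W. Zhang \cite{Zw}, see also \cite{YZZ}. Playing Jacobi forms against $\GL_2$-symmetry goes back to Aoki \cite{Ao}, specialisation at torsion points is used in \cite{BR,Rau}, and our proof of convergence follows Pollack's strategy \cite{Po}. The derivative operator in Section 8 is Kolyvagin's.

\subsection{Definitions and notation}
Let $O$ be the ring of integers of $F$, $d=[F:\QQ]$, and $\N,\Tr$ the norm and trace to $\QQ$. A hat denotes finite adeles, and $\ee(z)=e^{2\pi i\Tr z}$. Let $E\subset\CC$ be a number field containing the Hecke eigenvalues $a_\el(f),a_\el(g)$. Since $d$ is odd, $f$ and $g$ have associated abelian varieties $A_f,A_g$ over $F$, of dimension $[E:\QQ]$, with an action of $O_E$. For a prime $\lambda\mid p$ of $E$, with residue field $\FF_\lambda$, put
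$$\MM_\lambda=\Hom_{O_\lambda}(T_\lambda A_f\otimes T_\lambda A_g,\,O_\lambda(1)),\qquad V_\lambda=\MM_\lambda[1/p].$$
The Selmer group $H^1_f(F,V_\lambda/\MM_\lambda)$ consists of the classes lying, at every finite place $v$, in the image of $H^1_f(F_v,V_\lambda)$. The latter is the unramified subspace if $v\nmid p$ and the crystalline subspace if $v\mid p$. The group $\Sha(1)$ is the direct sum, over all $\lambda$, of the Selmer groups modulo their maximal divisible subgroups. The group $\Sha(2)$ is defined likewise from $T_\lambda A_f\otimes T_\lambda A_g$.

The hypothesis on $f$ and $g$ stated above is in force throughout. Call a prime $\el$ {\em separating} if it has a totally positive generator and $a_\el(f)\neq a_\el(g)$. There are infinitely many. Otherwise the two Galois representations would be isomorphic over the narrow Hilbert class field, hence twists by a character of its Galois group.

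Fix an ideal $\NN\neq O$ divisible by both levels (to be enlarged at the start of \S 3). ``For almost all $\lambda$'' means outside a finite set, which never depends on the class $s$. We always suppose that $p>3$ is unramified in $E$ and $F$, and prime to $\NN$. Until \S 9 we suppose that $F\neq\QQ$.

\section{Selmer classes and group schemes}
Put $W_f=A_f[\lambda]$, $W_g=A_g[\lambda]$ and $W_f^D=\Hom(W_f,\mu_p)\simeq W_f$. A class $s$ in $H^1(F,W)$, where $W=\MM_\lambda/\lambda$, is an extension of $\FF_\lambda[G_F]$-modules
\begin{equation}\label{ext}0\rightarrow W_f^D\rightarrow W_s\rightarrow W_g\rightarrow 0.\end{equation}
\begin{defi}
The class $s$ is {\em flat} if (\ref{ext}) splits on the inertia group at every finite $v\nmid p$, and $W_s$ extends to a finite flat group scheme at every $v\mid p$.
\end{defi}
\begin{lem}\label{flat}
For almost all $\lambda$ the following hold.
\begin{enumerate}
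\item $W_f$ and $W_g$ are absolutely irreducible and non-isomorphic.
\item If the Selmer group is non-zero, there is a non-zero flat $s\in H^1(F,W_1)$. Here $W_1$ is a direct summand of $W$, each of whose non-zero submodules has a non-zero vector fixed by some complex conjugation. If $g$ is not a twist of $f$ then $W_1=W$.
\end{enumerate}
\end{lem}
\begin{proof}
For irreducibility see Proposition 3.1 of \cite{Di}. Suppose that $W_i\simeq W_j\otimes\psi$, with $i,j\in\{f,g\}$. Taking determinants, $\psi^2=1$. By \cite{Ray}, on inertia above $p$ the character $\psi$ is a product of fundamental characters with exponents $0,\pm1$, so it is unramified there, as $p>3$. Thus $\psi$ is one of the finitely many characters of order at most $2$ unramified outside $\NN\infty$. Comparing Hecke eigenvalues, for almost all $\lambda$ we have $i=j\otimes\psi$. In particular (1) holds.

Each $\psi$ with $g=f\otimes\psi$ gives a line in $\MM_\lambda$, on which the quadratic form $\det$ is unimodular. Split off these mutually orthogonal lines. Their Selmer groups are controlled by the class groups of finitely many fields, so vanish for almost all $\lambda$. Let $W_1$ be the reduction of the orthogonal complement. By the above and Schur's lemma, it has no $1$-dimensional submodule.

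Let $G^c$ be the closed normal subgroup generated by the complex conjugations. If $W_i|_{G^c}$ were absolutely reducible, it would be a sum of two distinct characters, giving $i=i\otimes\psi$ with $\psi\neq1$ totally even. This is impossible in weight $2$. So by Schur's lemma, a submodule of $W$ on which every complex conjugation acts as $-1$ has dimension at most $1$. Hence $W_1$ is as claimed.

A Selmer element of order $\lambda$ comes from some non-zero $s\in H^1(F,W_1)$, which at each $v$ lifts to a class in $H^1(F_v,\MM_\lambda)$ mapping into $H^1_f(F_v,V_\lambda)$. If $v\mid p$ then $W_s$ is the reduction of a lattice in a crystalline representation with Hodge-Tate weights $0,1$, so is finite flat \cite{Br}. If $v\nmid p$ it suffices that $H^1(I_v,\MM_\lambda)$ be torsion-free. This is clear for $v\nmid\NN$. For $v\mid\NN$, a fixed open subgroup of $I_v$ acts on $T_\lambda A_i$ through the monodromy operator, which comes from Grothendieck's integral monodromy pairing. For almost all $\lambda$ it is therefore either zero or non-zero modulo $\lambda$. The cokernel of the monodromy operator on $\MM_\lambda$ is then torsion-free, as required.
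\end{proof}
From now on $s$ is a flat class. Let $\cA_f,\cA_g$ be the identity components of the N\'eron models over $O$, and $\cG_i=\cA_i[\lambda]$. Let $\cG_f^D$ be the Cartier dual of $\cG_f$ above $p$, and the \'etale direct image of $W_f^D$ away from $p$. There is a pairing $\cG_f\times\cG_f^D\rightarrow\mu_p\subset\Gm$, and (\ref{ext}) extends to an exact sequence of fppf sheaves of $\FF_\lambda$-modules
\begin{equation}\label{ext2}0\rightarrow\cG_f^D\rightarrow\cG_s\rightarrow\cG_g\rightarrow0.\end{equation}
Above $p$ this follows from \cite{Ray}. Away from $p$, take for $\cG_s$ the preimage of $\cG_g$ in the direct image of $W_s$. Note that {\em (\ref{ext2}) splits over the strict henselisation of $O$ at any $v\nmid p$.}

Let $\partial_s$ be the connecting map of (\ref{ext2}). For an $O$-scheme $Y$, let $\delta:\cA_i(Y)\rightarrow H^1(Y,\cG_i)$ be the $\lambda$-part of the Kummer map for multiplication by $p$. For $y_1\in\cA_f(Y)$ and $y_2\in\cA_g(Y)$ put
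$$[y_1,y_2]=\delta y_1\cup\partial_s\delta y_2\in H^3(Y,\Gm).$$
For a number field $H$ we have $H^3(O_H,\Gm)[p]=\FF_p$, compatibly with norms (\cite{Mi}, II.2). For $Y=\mathrm{Spec}\,O_H$ we define
$$\langle y_1,y_2\rangle_H=\bigl(e\mapsto[ey_1,y_2]\bigr)\in\Hom(\FF_\lambda,\FF_p)\simeq\FF_\lambda .$$
This is $O_E$-bilinear and Galois-invariant. Extending $H$ multiplies it by the degree.

\section{Zero-cycles on a product of Shimura curves}
Let $B$ be a quaternion algebra over $F$ ramified exactly at all the real places but one, with reduced norm $\nr$. Let $R\subset\hat B\simeq M_2(\hat F)$ be the order of integral matrices that are upper triangular modulo $\NN$, and $U=\hat F^\times R^\times$. Let $X/F$ be the projective Shimura curve with
$$X(\CC)=B^\times\backslash(\CC-\mathbb R)\times\hat B^\times/U .$$
Elliptic elements of prime order lie in finitely many CM fields. Multiplying $\NN$ by a large prime inert in each, we arrange that there are none.

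Fix a separating prime $\rr\nmid\NN$. Fix a CM field $K\subset B$, quadratic over $F$, in which the primes dividing $\NN$ split, $\rr$ is inert, and some finite prime ramifies. Choose the isomorphism $\hat B\simeq M_2(\hat F)$ so that $\hat O_K\subset R$, and so that $K_v$ is the algebra of diagonal matrices for $v\mid\NN$.

By a {\em Heegner point} we mean a point $[z,b]$, with $z$ fixed by any CM field $K'\subset B$, such that $b_v^{-1}K'_vb_v$ is $R_v^\times$-conjugate to $K_v$ for all $v\mid\NN$. A zero-cycle on $X\times X$ is {\em admissible} if it is $F$-rational and supported on pairs of Heegner points. This is preserved by the Hecke operators $T_\el$, $\el\nmid\NN$, on either factor.

We consider only those $h\in\hat B^\times$ with $h_v\in R_v^\times K_v^\times R_v^\times$ for all $v\mid\NN$. Let $C_h$ be the Shimura curve of level $U_h=U\cap h^{-1}Uh$, with
$$\iota_h:C_h\rightarrow X\times X,\qquad[z,b]\mapsto([z,b],[z,bh^{-1}]).$$
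A divisor on $C_h$ is admissible if each of its points has admissible image. Note that $\nr(U_h)\supset\hat O^\times$.

We need the following facts on integral models, from \cite{Ca} (see also \S 1 of \cite{Zs}).
\begin{enumerate}
\item[(M1)] These curves have normal projective models $\cX,\cC_h$ over $O$, smooth where the level is maximal. Degeneracy maps extend to finite morphisms.
\item[(M2)] The closure of a Heegner point lies in the smooth locus $\cX^{\mathrm{sm}}$. (At $v\mid\NN$ the point is ordinary, with connected or \'etale level subgroup, and there $\cX$ is locally isomorphic to the curve of level prime to $v$.)
\item[(M3)] Let $\el\nmid\NN$ have a totally positive generator, let $h_\el=1$, and put $h'=h\cdot\mathrm{diag}(1,\varpi_\el)$. The two degeneracy maps $\beta_0,\beta_1:\cC_{h'}\rightarrow\cC_h$ send any irreducible component of any closed fibre to the same component. (In the tower, the adeles prime to $v$ act on the irreducible components above $v$ through the reduced norm, as they do on connected components.)
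\end{enumerate}
Let $\pi_f:X\rightarrow A_f$ be the parametrisation by the newform $f$, normalised using the Hodge class as in \cite{CV}, and likewise $\pi_g$. After multiplication by a fixed integer, $\pi_i$ extends to $\cX^{\mathrm{sm}}\rightarrow\cA_i$ and $\pi_i(T_\el P)=a_\el(i)\pi_i(P)$. Using (M2), define a homomorphism $t$ from admissible cycles to $\FF_\lambda$ by
$$t(P)=\langle\pi_f(P_1),\pi_g(P_2)\rangle_H$$
for a closed point $P=(P_1,P_2)$ with residue field $H$. If $p>\N\el+1$, the points of $T_\el P_i$ are defined over an extension of $H$ of degree prime to $p$, so bilinearity gives
\begin{equation}\label{hecke}t((T_\el\times1)Z)=a_\el(f)t(Z),\qquad t((1\times T_\el)Z)=a_\el(g)t(Z).\end{equation}
Call a rational function on $C_h$ {\em horizontal} if its divisor on $\cC_h$ has no vertical part.
\begin{lem}\label{pencil}
Let $\Psi\in F(C_h)^\times$ be horizontal, with admissible divisor, and non-constant on every component of the fibres above $p$. Then $t(\iota_{h*}\dv\Psi)=0$.
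\end{lem}
\begin{proof}
Let $\cC^{\mathrm{bad}}\subset\cC_h$ be the closed set not mapping to $\cX^{\mathrm{sm}}\times\cX^{\mathrm{sm}}$. It lies above $\NN$, and by (M2) $\Psi$ is a unit near it, so takes finitely many values on it. Let $\Sigma\subset\PP^1_O$ be the finite set of closed points consisting of these values, and of the values on the vertical components where $\Psi$ is constant. It misses the sections $0$ and $\infty$, and the fibres above $p$.

The normalisation $Y$ of the closure of the graph of $\Psi$, restricted over $\PP^1_O-\Sigma$, is finite and flat over it, and maps to $\cA_f\times\cA_g$. For $e\in O_E$, let $\omega\in H^3(\PP^1_O-\Sigma,\Gm)$ be the norm of $[e\pi_f,\pi_g]\in H^3(Y,\Gm)$. Then $t(\iota_{h*}\dv\Psi)(e)=0^*\omega-\infty^*\omega$.

The obstruction to extending $\omega$ across $x\in\Sigma$ lies in $H^4_x(\PP^1_O,\Gm)$. The sheaves $\mathcal H^i_x(\Gm)$ vanish for $i\leq3$, by purity for units, Picard groups and Brauer groups on a regular surface. So the obstruction may be computed on the strict henselisation at $x$. There (\ref{ext2}) splits, so $\omega=0$. Hence $\omega$ extends to $\PP^1_O$.

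Finally, the derived direct image of $\Gm$ from $\PP^1_O$ to $O$ is $\Gm\oplus\ZZ[-1]$, the second summand being given by $\mathcal O(1)$ (\cite{Gr}, Corollaire 3.2). Since $\mathcal O(1)$ is trivial along $0$ and $\infty$, we have $0^*\omega=\infty^*\omega$.
\end{proof}
\begin{prop}\label{principal}
Fix $h$. For almost all $\lambda$, $t(\iota_{h*}\dv\Psi)=0$ for every $\Psi\in F(C_h)^\times$ with admissible divisor. One exceptional set serves for all $h$ such that $h_v\in U_v$ for $v\mid\NN\rr$.
\end{prop}
\begin{proof}
Choose a separating $\el\nmid\NN$ with $h_\el\in U_\el$, taking $\el=\rr$ in the second case. We may suppose that $h_\el=1$. By (M3), $\Psi'=\beta_0^*\Psi/\beta_1^*\Psi$ is horizontal on $C_{h'}$. Its divisor is admissible, and by (\ref{hecke})
$$t(\iota_{h'*}\dv\Psi')=(a_\el(g)-a_\el(f))\,t(\iota_{h*}\dv\Psi).$$
Fix one non-constant $\Theta$ on $C_h$ with admissible divisor. (If there is none, there is nothing to prove.) In the second case take it to be the pullback, by the first projection, of a fixed function on $X$ with divisor supported on Heegner points. This exists by the Mordell-Weil theorem. No non-empty finite set of points is stable under $T_\el$, so $\Theta'$ is non-constant. For almost all $p$ it is therefore non-constant on every component above $p$. In the second case this is uniform in $h$, by (M1). Now apply Lemma \ref{pencil} to $\Theta'$, and to $\Psi'\Theta'^n$ with $n$ large.
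\end{proof}

\section{Special cycles and Jacobi forms}
Let $T=[n,r,m]=nX^2+rXY+mY^2$ denote a totally positive definite form over $F$, and put $|T|=\N(nm-r^2/4)$. For $x=(x_1,x_2)\in\hat B^2$ put $Q(x)=\nr(Xx_1+Yx_2)$. Call $x$ {\em admissible} if, for each $v\mid\NN$, it is a basis of $u_2^{-1}K_vu_1$ for some $u_1,u_2\in R_v^\times$. This is an open condition. Call $x$ {\em special} if moreover $Q(x)=\alpha T$ for some $T$ and some $\alpha\in\hat F^\times$.

For special $x$, $x_2^{-1}x_1$ is a root of $mX^2-rX+n$. So it equals $b^{-1}\kappa b$, with $b\in\hat B^\times$ and $\kappa\in B$ generating a CM field $K_T$, which is split at the primes dividing $\NN$. Let $z^\pm$ be the fixed points of $\kappa$. Put
$$D(x)=\sum_\pm\sum_u[z^\pm,ub]\ \text{ on }C_{x_2},\qquad Z(x)=\iota_{x_2*}D(x),$$
where $u$ runs over $K_T^\times\backslash\hat K_T^\times/(\hat K_T^\times\cap bU_{x_2}b^{-1})$. By Shimura's reciprocity law, $D(x)$ is the trace to $F$ of $[z^+,b]$ from a ring class field. It is admissible. Since $bx_1^{-1}=\kappa^{-1}bx_2^{-1}$, and similarly for any $F$-linear combination of $x_1$ and $x_2$, we have $Z(x\gamma)=Z(x)$ for $\gamma\in\GL_2(F)$. Also $Z(u_2^{-1}xu_1)=Z(x)$ for $u_i\in U$.

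Let $\cK$ be the group of maps $x\mapsto u_2^{-1}xu_1$ with $u_i\in R^\times$ and $\nr u_1=\nr u_2$. Let $\cS$ be the space of $\cK$-invariant Schwartz functions on $\hat B^2$ supported on admissible pairs. For $\phi\in\cS$ define the finite sum
$$Z(T,\phi,\alpha)=\sum_{x\in\cK\backslash\{Q(x)=\alpha T\}}\phi(x)Z(x).$$
Put $\phi^a(x)=\phi(xa)$ for $a\in\GL_2(\hat F)$. For $\gamma\in\GL_2(F)$ and totally positive $c\in F$,
\begin{equation}\label{sym}Z(T[\gamma],\phi,\alpha)=Z(T,\phi^\gamma,\alpha),\qquad Z(cT,\phi,\alpha)=Z(T,\phi,c\alpha).\end{equation}
The cycles are also unchanged when $\alpha$ is multiplied by an element of some open subgroup depending only on $\phi$. Unwinding the definition,
\begin{equation}\label{cosets}Z(T,\phi,\alpha)=\sum_\pm\sum_{(b_1,b_2)}\phi(b_2^{-1}\kappa b_1,b_2^{-1}b_1)\,([z^\pm,b_1],[z^\pm,b_2]),\end{equation}
summed over pairs with $\nr b_1=\alpha m\nr b_2$, modulo $K_T^\times\hat F^\times$ on the left and $\cK$ on the right. As there are no elliptic elements, Hecke operators on $X\times X$ may be transferred to $\phi$ in (\ref{cosets}), just as for Yoshida's lift \cite{Y}.

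We let $\Sp_4(\hat F)$ act on Schwartz functions by the Weil representation for $\alpha^{-1}\nr$. It contains two copies of $\SL_2$, acting on the variables $x_1$ and $x_2$.
\begin{lem}\label{jacobi}
Fix $\phi$ and $\alpha$. There is a congruence subgroup $\Gamma\subset\SL_2(O)$ such that, for every totally positive $m$, every $h$ with $\nr h=\alpha m$, and every homomorphism $\theta:\Pic(C_h)\rightarrow\CC$,
$$J(\tau,\zeta)=\sum_{n,r}\ \sum_{Q(x_1,h)=\alpha[n,r,m]}\phi(x_1,h)\,\theta(D(x_1,h))\,\ee(n\tau+r\zeta)$$
is a holomorphic Jacobi form of weight $2$ and index $m$, for $\Gamma$ and some lattice. Here $x_1$ is taken modulo the stabiliser of $h$ in $\cK$. More generally, if $\gamma$ in the first $\SL_2(F)$ takes $\phi$ to $\phi'\in\cS$, then it takes $J$ to the series for $\phi'$.
\end{lem}
\begin{proof}
Write $x_1=h(r/2m+x_0)$. Then $x_0$ has trace zero and $m\nr x_0=n-r^2/4m$. Up to a constant factor, $D(x_1,h)$ is the image of Kudla's special divisor attached to $x_0$, on the Shimura curve of the ternary space $(B^{\mathrm{tr}=0},m\nr)$. By Theorem 1.3 of \cite{YZZ}, the generating series of the classes of these divisors, weighted by a Schwartz function, is a Hilbert modular form of weight $3/2$, depending on the Schwartz function equivariantly for the Weil representation. (Here it has no constant term, since $\phi\in\cS$.) So $J$ is a finite sum of products of such forms with Jacobi theta functions of the unary space $(F,mX^2)$. It transforms by the Weil representation of the orthogonal sum, which multiplication by $h$ identifies with $(\hat B,\alpha^{-1}\nr)$. Take $\Gamma$ to fix $\phi$.
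\end{proof}
We shall also use reduction theory \cite{Bo}. Given a congruence subgroup $\Delta\subset\GL_2(O)$, there is a finite set $\Xi\subset\GL_2(F)$ such that every $T$ is $\Delta$-equivalent to some $T_0[\xi]$, with $\xi\in\Xi$ and $T_0=[n_0,r_0,m_0]$ {\em reduced}. This means that the conjugates of $m_0$ are of comparable size, as are those of $n_0$, that $|r_0|\ll m_0\ll n_0$, and that $|T_0|\asymp\N m_0\,\N n_0$. For fixed $\phi$ and $\alpha$, the $T$ that occur lie in a lattice, so $\N m_0\gg1$.

\section{Integrality and growth properties}
The point of the next lemma is that the constants do not depend on the index.
\begin{lem}\label{sturm}
Fix a congruence subgroup $\Gamma$ and a lattice in $F^2$. There are positive integers $A,M$ with the following property. Let $J=\sum a(n,r)\ee(n\tau+r\zeta)$ be a Jacobi form of weight $2$ and any index $m$ for $\Gamma$, supported on those $(n,r)$ in the lattice for which $n-r^2/4m$ is totally positive. Call $a(n,r)$ {\em initial} if $\Tr(n-r^2/4m)\leq A$.
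\begin{enumerate}
\item If the coefficients are integers, and a prime $p\nmid M$ divides the initial ones, then it divides them all.
\item If the initial coefficients are at most $1$ in absolute value, then
$$|a(n,r)|\leq M(1+\N m)\bigl(1+\N(n-r^2/4m)^2\bigr).$$
\end{enumerate}
\end{lem}
\begin{proof}
For $\mu=(\mu_1,\mu_2)\in F^2$ put $J_\mu(\tau)=\ee(m\mu_1^2\tau)J(\tau,\mu_1\tau+\mu_2)$. This is a Hilbert modular form of weight $2$ and some level. Up to roots of unity, it depends only on $\mu$ modulo a lattice, and $J_\mu|\gamma=J_{\mu\gamma}$ for $\gamma\in\Gamma$. The coefficient $a(n,r)$ contributes to the exponent
$$\nu=(n-r^2/4m)+m(\mu_1+r/2m)^2 ,$$
so exponents with $\Tr\nu\leq A$ involve only initial coefficients.

(1) We may suppose that $\Gamma$ is a neat principal congruence subgroup. There is $A_0$ such that, for primes $\pp$ above almost all $p$, a $\pp$-integral form of parallel weight $k$ for $\Gamma$, non-zero modulo $\pp$, has a unit coefficient with $\Tr\nu\leq A_0k$. Indeed, it gives a non-zero section of $\underline\omega^k$ on the reduction of a smooth projective toroidal compactification \cite{Rap}. If this vanishes to order $e$ along a fixed boundary divisor $D$ over $\infty$, and $\mathcal L$ is ample, then $e(D\cdot\mathcal L^{d-1})\leq k(\underline\omega\cdot\mathcal L^{d-1})$. These intersection numbers do not depend on $p$, and $e\gg\min\Tr\nu$.

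Take $A\geq2A_0$ and suppose that $J\not\equiv0$. By linear independence of characters, $J_\mu\not\equiv0\pmod\pp$ for some $\mu=(0,\mu_2)$ with denominator prime to $p$. For suitable $k$ the set $\{J_{\mu\gamma}^k:\gamma\in\Gamma\}$ is finite and permuted by $\Gamma$. Suppose that exactly $j$ of its members are non-zero modulo $\pp$. Its $j$th elementary symmetric function has weight $2jk$ for $\Gamma$, and is congruent to the product of those members. So it is non-zero modulo $\pp$, with all its unit coefficients at $\Tr\nu>jkA$. This is a contradiction.

(2) Put $S(\tau)=\sup_\mu|J_\mu(\tau)|$ and $y=\mathrm{Im}\,\tau$. Then $S(\tau)\N y$ is $\Gamma$-invariant and locally bounded. Modulo $\Gamma$, the half-space is covered by a compact set $\Omega$ and finitely many cusp neighbourhoods $\gamma_i\{\N y\geq Y\}$, whose boundaries lie in $\Gamma\Omega$. Let $S_0=\sup_\Omega S$. The Phragm\'en-Lindel\"of principle, on the half-planes $u\mapsto\mathrm{Re}\,\tau+uy$, gives $J_\mu|\gamma_i\ll S_0$ on $\N y\geq Y$. The height of $\tau$ at any cusp is $\ll\max(\N y,\N y^{-1})$, so
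\begin{equation}\label{sup}S(\tau)\ll S_0(1+\N y^{-2})\quad\text{for all }\tau,\end{equation}
with a constant depending only on $\Gamma$.

Choose $\epsilon>0$ with $y\geq2\epsilon$ on $\Omega$. For $\tau\in\Omega$, the function $u\mapsto J_\mu(\tau+(u-i\epsilon)(1,\ldots,1))$ is $O(S_0)$ on $\mathrm{Im}\,u\geq0$, and has frequencies $\Tr\nu$. Convolve it with $Ak(Au)$, where $k$ is a fixed Schwartz function whose Fourier transform is $1$ on $[0,\frac12]$ and is supported in $[-1,1]$. The result involves $O_A(1+\N m)$ coefficients $a(n,r)$, all initial. The remainder is $O(S_0)$, uniformly in $A$, and has frequencies at least $A/2$, so at $u=i\epsilon$ it is $O(S_0e^{-\pi A\epsilon})$. For $A$ large this is at most $S_0/2$, whence $S_0\ll1+\N m$.

Finally take $\mu_1=-r/2m$ and $y=(n-r^2/4m)^{-1}$ in (\ref{sup}), and extract $a(n,r)$ by Fourier inversion in $\mathrm{Re}\,\tau$ and $\mu_2$.
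\end{proof}

\section{The vanishing of a Yoshida lift}
\begin{prop}\label{zero}
Let $w$ be a homomorphism from admissible cycles to $\CC$. Suppose that it satisfies (\ref{hecke}) for all $\el\nmid\NN$, and kills $\iota_{h*}\dv\Psi$ whenever $\dv\Psi$ is admissible. Then $w(Z(x))=0$ for every special $x$.
\end{prop}
\begin{proof}
Since $\phi$ may be chosen to isolate the orbit of $x$, it suffices to prove the vanishing of the series
$$Y_{\phi,\alpha}(\boldsymbol\tau)=\sum_Tw(Z(T,\phi,\alpha))\,\ee(\mathrm{tr}\,T\boldsymbol\tau),$$
where $\boldsymbol\tau$ lies in the Hilbert-Siegel half-space of genus $2$. Each $w\circ\iota_{h*}$ factors through a subgroup of $\Pic(C_h)$, and extends to the whole. So Lemma \ref{jacobi} applies to the Fourier-Jacobi coefficients.

{\em Convergence.} Let $\Delta$ fix $\phi$, and let $\beta(u)$ be the maximum of $|w(Z(T,\phi,\alpha))|$ over the finitely many $\Delta$-classes with $|T|\leq u$. If $T=T_0[\xi]$ with $T_0$ reduced, then $\N m_0\ll|T|^{1/2}$. Apply Lemma \ref{sturm}(2) to the coefficient of index $m_0$ in $Y_{\phi^\xi,\alpha}$. Its initial coefficients belong to forms $T'$ with $|T'|\leq A^d\N m_0$. Using (\ref{sym}), we get $\beta(u)\leq Cu^3\beta(Cu^{1/2})$ for $u\geq1$, with $C$ constant. By iteration $\beta$ has polynomial growth, so the series converges.

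{\em Modularity.} In weight $2$, $Y_{\phi,\alpha}$ is invariant under a lattice of translations, under $\Delta$, and under congruence subgroups of both copies of $\SL_2$. Taking commutators, it is invariant under a lattice in every root subgroup, hence under a congruence subgroup of $\Sp_4(F)$ \cite{Ti,BMS}.

Now $\Sp_4(\hat F)$ acts on the forms of all levels. By (\ref{sym}), the map $\phi\mapsto Y_{\phi,\alpha}$ commutes with $\GL_2(F)$. By Lemma \ref{jacobi} and strong approximation, it commutes with those elements of either $\SL_2(\hat F)$ that are diagonal at the primes dividing $\NN$. Hence it commutes with $\GL_2(\hat F)$, and with $\Sp_4(F_\el)$ for $\el\nmid\NN$. In view of (\ref{sym}), the $Y_{\phi,\alpha}$ for varying $\alpha$ are the components of one automorphic form $Y$ on $\GSp_4$, as for a definite algebra. Its central character is trivial, since $Z(cx)=Z(x)$ for $c\in\hat F^\times$.

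{\em Hecke eigenvalues.} Let $\el$ lie outside a finite set, so that $\phi_\el$ is the characteristic function of $R_\el^2$. Let $\alpha_f^{\pm1},\alpha_g^{\pm1}$ be the unitary Satake parameters of $f$ and $g$. By \cite{Ral}, the spherical Hecke algebra of $\Sp_4(F_\el)$ acts on $\phi_\el$ through that of the orthogonal group of $B_\el$, by the map dual to $\mathrm{SO}_4\subset\mathrm{SO}_5$. So by (\ref{hecke}) and (\ref{cosets}), $Y$ has standard parameter $\{1,\alpha_f^{\pm1}\alpha_g^{\pm1}\}$. This determines the spinor parameter up to sign.

To fix the sign, take $x\in R_\el^2$ with $Q(x)\equiv0\pmod\el$. According as $x$ has rank $2$, $1$ or $0$ modulo $\el$, it lies in $1$, $2$ or $2(\N\el+1)$ maximal isotropic subspaces of $R_\el/\el$. These subspaces index the terms of $T_\el\times1+1\times T_\el$. The same numbers give the multiplicity with which $x$ is counted in
$$a(\varpi T)+\sum_{D}a(T[D]/\varpi)+\N\el\;a(T/\varpi),$$
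where $D$ runs over the sublattices of index $\el$. This is the usual formula for the action of $T(\el)$ on Fourier coefficients in weight $2$. So, as in \cite{Y}, $T(\el)$ has eigenvalue $a_\el(f)+a_\el(g)$, and the spinor parameter is $\{\alpha_f^{\pm1},\alpha_g^{\pm1}\}$.

A non-zero constant term would make these the parameters of an isobaric sum containing a character, or of the form $\sigma\boxplus\sigma^\vee$. Since $f\neq g$, this is impossible by \cite{JS}. So $Y$ is cuspidal.

{\em The sign.} Suppose that the coefficient at $T$ is non-zero. Then some cuspidal $\Pi$ with the above parameters has a non-zero Bessel period for $(K_T,\Lambda)$. Here $\Lambda$ is an idele class character of $K_T$ trivial on the ideles of $F$, and trivial at infinity because $Y$ is scalar-valued. Theorem 1.1(1) of \cite{FM}, whose local hypothesis holds as soon as one finite component is unramified and tempered, says that $L^S(\frac12,\Pi\times\mathrm{AI}(\Lambda))\neq0$ for large finite $S$. This value is the product of the central values of $L^S(f/K_T,\Lambda,\cdot)$ and $L^S(g/K_T,\Lambda,\cdot)$. But every prime dividing $\NN$ splits in $K_T$, so both have root number $(-1)^d=-1$ (\cite{CV}, \S 1.1). This is a contradiction.
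\end{proof}
\begin{cor}\label{each}
Fix a special $x$. For almost all $\lambda$, $t(Z(x))=0$.
\end{cor}
\begin{proof}
By Proposition \ref{zero} and linear algebra, $Z(x)$ is a finite $E$-linear combination of Hecke relations and cycles $\iota_{h*}\dv\Psi$. Apply (\ref{hecke}) and Proposition \ref{principal}.
\end{proof}

\section{A descent on discriminants}
\begin{prop}\label{descent}
Fix $\alpha$, and an integer-valued $\phi\in\cS$. Suppose that on its support $x_2\in R_v^\times$ for $v\mid\NN\rr$, $x_1\in R_\rr$, and $Q(x)$ is anisotropic modulo $\rr$. Then for almost all $\lambda$, $t(Z(T,\phi,\alpha))=0$ for all $T$.
\end{prop}
\begin{proof}
Lemma \ref{jacobi} ignores torsion in $\Pic(C_h)$, so we first remove it. For $h=x_2$ with $x$ in the support, $C_h$ has good reduction at $\rr$. By the Eichler-Shimura relation, $\eta=T_\rr-\N\rr-1$ kills the torsion of $\Pic(C_h)$ of order prime to $\rr$. Put
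$$Z^\eta(T,\phi)=\sum_{x\in\cK\backslash\{Q(x)=\alpha T\}}\phi(x)\,\iota_{x_2*}\eta D(x).$$
Both coordinates of a point of $Z(x)$ give the same vertex of the tree at $\rr$, the one fixed by the unramified torus $K_{T,\rr}^\times$. This torus permutes the $\N\rr+1$ neighbours simply transitively, through its tame quotient. The cycle $\iota_{x_2*}T_\rr D(x)$ replaces the point by the pairs of equal neighbours. If $x_2$ is replaced by another combination $x_2b^{-1}\kappa'b$ of $x_1$ and $x_2$, the second neighbour is rotated by $\kappa'$. This has two consequences.

First, $Z^\eta(T,\phi)$ depends only on the class of $T$ under a congruence subgroup $\Delta$ fixing $\phi$ and trivial modulo $\rr$. Secondly, let $\gamma_j\in\SL_2(O)$ be close to $1$ at $\NN$, with second columns running over $\PP^1(O/\rr)$. Then
$$\sum_jZ^\eta(T[\gamma_j],\phi^{\gamma_j^{-1}})=\bigl(T_\rr\times T_\rr-(\N\rr+1)^2\bigr)Z(T,\phi,\alpha).$$
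The $\phi^{\gamma_j^{-1}}$ satisfy the same hypotheses as $\phi$, and $a_\rr(f)a_\rr(g)\neq(\N\rr+1)^2$. So it suffices to prove that, for almost all $\lambda$, $t(Z^\eta(T,\phi))=0$ for all $T$. We may suppose that $T=[n,r,m]=T_0[\xi]$ with $T_0$ reduced. Then
$$\N m\ll\N n_0\ll|T|/\N m_0 .$$
Choose $C$ such that $\N m_0>C$ implies $A^d\N m\leq|T|/2$, with $A$ as in Lemma \ref{sturm}.

{\em The forms with $\N m_0\leq C$.} There are finitely many possible $m_0$, so the second entry of $x\xi^{-1}$ lies in finitely many $\cK$-orbits. Hence $Z(x)$ and $(T_\rr\times T_\rr)Z(x)$ are supported on the images of a fixed finite set of curves $C_h$. A fixed multiple of each of these $Z^\eta(T,\phi)$ therefore lifts to an admissible divisor on their disjoint union. By the Mordell-Weil theorem, the classes of these divisors are generated by finitely many of them. Each of the finitely many corresponding $Z^\eta(T,\phi)$ is a rational combination of cycles $Z(x')$. By Corollary \ref{each} and Proposition \ref{principal}, for almost all $\lambda$ we have $t(Z^\eta(T,\phi))=0$ for all these $T$ at once.

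{\em The forms with $\N m_0>C$.} Let $h$ run over the finitely many $\cK$-orbits of second entries of norm $\alpha m$ in the support of $\phi$. Consider the coefficients
$$\Bigl(\sum_{x_1}\phi(x_1,h)D(x_1,h)\Bigr)_h\ \in\ \bigoplus_h\Pic(C_h)/\text{torsion}$$
of the series of Lemma \ref{jacobi}. They span a free abelian group $L$ of finite rank. Let $L_0$ be the span of the initial ones. If $p\nmid M$ then $L_0\otimes\ZZ_{(p)}=L\otimes\ZZ_{(p)}$. For otherwise there would be $\theta:L\rightarrow\ZZ$ with $\theta(L_0)\subset p\ZZ$ and $\theta(L)\not\subset p\ZZ$, contradicting Lemma \ref{sturm}(1).

Now apply $\eta$, and the uniform part of Proposition \ref{principal}. Outside a finite set of $\lambda$ not depending on $T$, we find that $t(Z^\eta(T,\phi))$ is a linear combination of values $t(Z^\eta(T',\phi))$ with $|T'|\leq A^d\N m\leq|T|/2$. The proposition follows by induction on $|T|$.
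\end{proof}
For $\cc$ prime to $\NN\rr$, let $O_\cc=O+\cc O_K$, and let $K[\cc]$ be the ring class field with group $\hat K^\times/K^\times\hat F^\times\hat O_\cc^\times$. Let $P_\cc=[z,b_\cc]\in X(K[\cc])$ be the usual Heegner point. Here $z$ is fixed by $K$, and $b_\cc$ is supported at $\cc$, with $\hat K\cap b_\cc Rb_\cc^{-1}=\hat O_\cc$.
\begin{cor}\label{orth}
For almost all $\lambda$, for all $\cc$ and all $\sigma,\sigma'\in\Gal(K[\cc]/K)$,
$$\langle\sigma\pi_f(P_\cc),\sigma'\pi_g(P_\cc)\rangle_{K[\cc]}=0 .$$
\end{cor}
\begin{proof}
Fix $\kappa\in O_K$ generating $O_K$ at the primes dividing $\NN\rr$. The quantity in question is $t(Z(x))$, where $x=b_\cc^{-1}u^{-1}(\kappa,1)b_\cc$, for some $u\in\hat K^\times$ which we may take trivial at $\NN\rr$. Say $Q(x)=\alpha T$. Define $\phi=\otimes\phi_v$, independent of $\cc$ and $u$, as follows. For $v\mid\NN\rr$, $\phi_v$ is the characteristic function of a small $\cK_v$-stable neighbourhood of $(\kappa,1)$, in which the fibres of $Q$ are single orbits. Elsewhere it is that of $R_v^2$.

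For $v\nmid\NN\rr$ choose $a_v\in\GL_2(F_v)$ with $x_va_v=b_\cc^{-1}(\kappa_v,1)b_\cc$, where $O_{\cc,v}=O_v[\kappa_v]$. The pairs in $R_v^2$ with the same $Q$ as this one, and linearly independent modulo $v$, form a single $\cK_v$-orbit: move the second entry to $1$, then conjugate the first to a companion matrix. Independence is automatic for $v\nmid\cc$. For $v\mid\cc$, by M\"obius inversion, the characteristic function of the independent pairs is an integral combination of $\GL_2(F_v)$-translates of $\phi_v$. So $Z(x)$ is an integral combination of cycles $Z(T,\phi^a,\alpha)$ with $a\in\GL_2(\hat F)$.

By (\ref{sym}) and the finiteness of class numbers, at the cost of changing $T$ we may take $(a,\alpha)$ in a fixed finite set, with $a$ trivial at $\NN\rr$. Now use Proposition \ref{descent}.
\end{proof}

\section{A non-zero Fourier coefficient}
Fix a prime $\pp_0\nmid\NN\rr$ of $F$ of degree one, above an odd prime $p_0$ unramified in $K$ and $E$. The quotient of $\Gal(K[\pp_0^\infty]/K)$ by its torsion is $\ZZ_{p_0}$. By Theorem 4.1 of \cite{CV}, for every large $n$ there is a character of this quotient, of conductor $\cc=\pp_0^n$, for which $\pi_f(P_\cc)$ has a non-zero component in $A_f(K[\cc])\otimes\CC$. The characters of the quotient with this conductor are conjugate over $E$, so they all have this property. The same holds for $g$. Fix such a $\cc$ and a ramified character $\chi$ of this kind, and put $H=K[\cc]$. Enlarge $E$ to contain the values of $\chi$, which does not affect the main theorem. Then
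$$y_f=\sum_{\gamma\in\Gal(H/K)}\chi^{-1}(\gamma)\,\gamma\pi_f(P_\cc),\qquad y_g=\sum_{\gamma\in\Gal(H/K)}\chi(\gamma)\,\gamma\pi_g(P_\cc)$$
have infinite order. For almost all $\lambda$ we have $p\nmid p_0[H:F]$, $A_i(H)[\lambda]=0$ and $\delta y_i\neq0$ in $H^1(H,W_i)$, which we now assume.

Let $\qq\nmid p\NN\rr\cc$ be inert in $K$, with $p\mid\N\qq+1$ and $a_\qq(f),a_\qq(g)\in\lambda$. It splits completely in $H/K$. The extension $H'=K[\cc\qq]$ of $H$ is cyclic of degree $\N\qq+1$, totally ramified above $\qq$ and unramified elsewhere. Let $\sigma$ be a generator of its Galois group, and $D_\qq=\sum_{j=0}^{\N\qq}j\sigma^j$. Define $y_f',y_g'$ in the same way as $y_f,y_g$, using $P_{\cc\qq}$ and lifts of the $\gamma$. Let $\Fr$ be a Frobenius element at $\qq$. The trace and congruence relations (\cite{Ne}, \S 4) say that
\begin{equation}\label{euler}\Tr_{H'/H}y_i'=a_\qq(i)y_i,\qquad\bar y_i'=\Fr\,\bar y_i,\end{equation}
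where the bar denotes reduction at any prime above $\qq$. Note that $\Fr^2$ acts trivially on $W_f$ and $W_g$.
\begin{prop}\label{recip}
$\langle y_f',D_\qq y_g'\rangle_{H'}\neq0$ if and only if
$$s(\Fr^2)\bigl(\delta y_f(\Fr^2)\otimes\delta y_g(\Fr^2)\bigr)\neq0 .$$
\end{prop}
\begin{proof}
Let $\rho:\mathrm{Spec}\,O_{H'}\rightarrow\mathrm{Spec}\,O_H$ be the covering, and $j$ the inclusion of the complement $\mathcal U$ of the primes $\Qq\mid\qq$. We work on the \'etale site of $O_H$, replacing fppf sheaves by their derived direct images. Since $\rho$ is \'etale over $\mathcal U$, and $\cG_i$ is finite \'etale near $\qq$, we have $\delta y_i'\in H^1(O_H,\cG_i\otimes\rho_*\FF_p)$.

The generic stalk of $\rho_*\FF_p$ is the space of functions $\varphi$ on $\ZZ/(\N\qq+1)$. Put $m_0(\varphi)=\sum\varphi(k)$ and $m_1(\varphi)=\sum k\varphi(k)$. The pairing $\Tr(\varphi\cdot D_\qq\varphi')$ is
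$$\pm\bigl(m_0(\varphi)m_1(\varphi')-m_1(\varphi)m_0(\varphi')\bigr).$$
So it is the determinant pairing on the rank $2$ quotient $\mathcal Q$ of $\rho_*\FF_p|_{\mathcal U}$ defined by $(m_0,m_1)$. The map $m_0$ makes $\mathcal Q$ an extension of $\FF_p$ by $\FF_p$, whose class is $\pm\log$, where $\log(\sigma)=1$. Both $m_0$ and $m_1$ kill the constants, which form the stalk at each $\Qq$. So $\rho_*\FF_p$ maps to $j_!\mathcal Q$, and $\delta y_i'$ gives a class $z_i\in H^1(O_H,\cG_i\otimes j_!\mathcal Q)$.

The class $m_0(z_i)\in H^1(O_H,j_!\cG_i)$ is the Kummer torsor of $\Tr y_i'$, trivialised at $\Qq$ by the point $\frac{\N\qq+1}p\bar y_i'$. (We tensor groups of points with $O_\lambda$.) By (\ref{euler}) the same torsor is trivialised globally by $\frac{a_\qq(i)}py_i$. Hence $m_0(z_i)$ is the boundary of $(u_{i,\Qq})\in\bigoplus_\Qq W_i$, where
$$u_{i,\Qq}=\frac{(\N\qq+1)\Fr-a_\qq(i)}p\,\bar y_i=-\Fr\cdot\delta y_i(\Fr^2).$$
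The last equality follows by applying $\Fr^2-a_\qq(i)\Fr+\N\qq=0$ to a $p$th part of $\bar y_i$.

In particular $z_g|_{\mathcal U}$ comes from a unique $\kappa_g\in H^1(\mathcal U,\cG_g)$, through $\FF_p\subset\mathcal Q$. The two trivialisations of $m_0(z_g)$ at $\Qq$ differ by $u_{g,\Qq}$, so the restriction of $\kappa_g$ to $H_\Qq$ is $\pm u_{g,\Qq}\otimes\log$. Therefore, for $e\in O_E$,
$$[ey_f',D_\qq y_g']=\pm\,e\,m_0(z_f)\cup\partial_s\kappa_g=\pm\sum_\Qq\mathrm{inv}_\Qq\bigl(s(eu_{f,\Qq}\otimes u_{g,\Qq})\cup\log\bigr),$$
where $\FF_\lambda(1)$ is mapped to $\mu_p$ by the trace.

The group $\Gal(H/K)$ permutes the $\Qq$ transitively, fixes $s$ and $\log$, and acts on $y_f$ and $y_g$ by inverse characters. So the $[H:K]$ terms are equal. At $\Qq$ the class $s$ is unramified and $\log$ is ramified. By local duality, a term is non-zero for some $e$ exactly when $s(\Fr^2)(u_{f,\Qq}\otimes u_{g,\Qq})\neq0$. Since $s(\Fr^2)$ is fixed by $\Fr$, this is the stated condition.
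\end{proof}
\begin{lem}\label{cheb}
For almost all $\lambda$, and any non-zero $s\in H^1(F,W_1)$, there is a prime $\qq$ as above satisfying the condition of Proposition \ref{recip}.
\end{lem}
\begin{proof}
Let $L=H(W_f,W_g)$. The group $\Gal(L/F)$ acts faithfully on
$$W_f\oplus W_g\oplus W\oplus\FF_p[\Gal(H/F)],$$
which has bounded dimension over $\FF_p$ and is semisimple, by \cite{Se}. The same is true of its normal subgroup $\Gal(L/H)$. By Theorem E of \cite{No}, for large $p$ the $H^1$ of either group in this module vanishes. So $s,\delta y_f,\delta y_g$ restrict to non-zero homomorphisms on $G_L$. Let $W'$ be the $\FF_\lambda$-span of $s(G_L)$. By Lemma \ref{flat} there is a complex conjugation $c$ with $(1+c)W'\neq0$. Consider the $G_K$-equivariant homomorphism
$$(\delta y_f,\delta(cy_f),\delta y_g,\delta(cy_g),s):G_L\rightarrow W_f(\chi^{-1})\oplus W_f(\chi)\oplus W_g(\chi)\oplus W_g(\chi^{-1})\oplus W'.$$
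Since $K/F$ ramifies at a prime not dividing $p\NN$, $W_f$ and $W_g$ remain absolutely irreducible and non-isomorphic over $K$. On inertia above $\pp_0$ the characters $\chi,\chi^{-1},1$ are distinct. So no two summands have a common constituent, and the image spans the whole sum. The cubic form
$$(u,u',v,v',\omega)\mapsto((1+c)\omega)\bigl((u+cu')\otimes(v+cv')\bigr)$$
is non-zero. By polarisation (as $p>3$), it is non-zero at the image of some $\gamma\in G_L$. By the Chebotarev density theorem, choose $\qq$ with $\Fr=c\gamma$ on a finite Galois extension of $F$ containing the fields cut out by these homomorphisms. Then $\qq$ is inert in $K$, and satisfies the required congruences. As $\Fr^2=(c\gamma c)\gamma$, the value of the cubic form is the quantity in Proposition \ref{recip}.
\end{proof}

\section{The finiteness of the Shafarevich-Tate group}
\begin{thm}\label{main}
Let $F$ be a totally real field of odd degree. Let $f$ and $g$ be cuspidal Hilbert newforms over $F$, of parallel weight $2$ and trivial character. Suppose that $g$ is not the twist of $f$ by any character of the narrow class group of $F$. Then $H^1_f(F,V_\lambda/\MM_\lambda)=0$ for all but finitely many $\lambda$, and the groups $\Sha(1)$ and $\Sha(2)$ are finite.
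\end{thm}
\begin{proof}
First let $F\neq\QQ$, and discard the finitely many $\lambda$ excluded above. If the Selmer group is non-zero, Lemma \ref{flat} gives a non-zero flat $s\in H^1(F,W_1)$. By Lemma \ref{cheb} and Proposition \ref{recip}, $\langle y_f',D_\qq y_g'\rangle_{H'}\neq0$ for some $\qq$. By bilinearity this contradicts Corollary \ref{orth} for the conductor $\cc\qq$.

If $F=\QQ$, make a base change to the cyclic cubic field $\QQ(\zeta_7)^+$, which has narrow class number one. The forms remain distinct, since twisting by a cubic character changes the central character. Restriction is injective on Selmer groups for $p\neq3$, so this case follows from the first.

Each Selmer group is cofinitely generated, so each $\lambda$-part of $\Sha(1)$ is finite. Hence $\Sha(1)$ is finite, and $\Sha(2)$ is dual to it by \cite{Fl1}.
\end{proof}
The proof used only that $s$ is flat, so it also gives the following.
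\begin{cor}
Let $A_1,A_2$ be modular elliptic curves over a totally real field of odd degree, not isogenous over $\overline\QQ$. For all but finitely many $p$, every extension of $A_2[p]$ by $A_1[p]$ that is killed by $p$, finite flat above $p$, and split on inertia at the other finite places, is split.
\end{cor}
We have not made the exceptional set of $\lambda$ explicit, and we do not determine the corank of the Selmer group at its members.

\subsection{Examples}
\begin{enumerate}
\item For any two non-isogenous elliptic curves $A_1,A_2$ over $\QQ$, the motive $h^1(A_1)\otimes h^1(A_2)(1)$ has finite $\Sha$. The curves may have complex multiplication, or be twists of one another.
\item Let $f\neq g$ have weight $2$, the same square-free level and the same Atkin-Lehner eigenvalues. This is the case $k'=k=2$ of the setting of \cite{BDS}, where $k'>k$ is assumed. Here $H^0(\QQ_v,V_\lambda)\neq0$ at every bad prime $v$, so the local conditions there have positive corank. The theorem applies regardless.
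\item Suppose that $g$ is not a twist of $f$ at all. Applying the theorem to the pairs $(f,g\otimes\psi)$, with $\psi$ quadratic, shows that its conclusions hold over every multiquadratic extension of $F$, for instance over every CM quadratic extension.
\end{enumerate}

\end{document}
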